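\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Nn}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Bb}{\mathcal B}
\newcommand{\Kk}{\mathcal K}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\title[Harmonic maps into closed manifolds]{Integro-differential and $n$-harmonic maps into closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $s\in(0,1)$ and $p=n/s$. We prove that critical points of
\[
\int_\Omega\int_\Omega\frac{|v(x)-v(y)|^p}{|x-y|^{n+sp}}\,dx\,dy,\qquad \Omega\subset\R^n,
\]
among maps into an arbitrary smooth closed manifold are H\"older continuous. This was known for homogeneous targets, for minimizers, and for $p=2$. The proof includes the endpoint $s=1$: weakly $n$-harmonic maps from $\Omega$ into any closed manifold are H\"older continuous. Instead of using compensation, we compare the flux of a solution through a ball with its energy in the ball, and rule out an extremal ball by a Pohozaev identity.
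\end{abstract}

\maketitle

\section{Introduction}
Let $\Omega\subset\R^n$ be open and let $\Nn\subset\R^N$ be a smooth compact submanifold without boundary. Let $s\in(0,1]$ and assume $p:=n/s>1$. For $v:\Omega\to\Nn$ we consider the conformally invariant energies
\[
E_s(v)=\int_\Omega\int_\Omega\frac{|v(x)-v(y)|^p}{|x-y|^{2n}}\,dx\,dy\quad(s<1),\qquad E_1(v)=\int_\Omega|\nabla v|^n\,dx .
\]

For $s<1$, Schikorra \cite{S15} proved that critical points are H\"older continuous when $\Nn$ is a round sphere. Mazowiecka and Schikorra extended this to homogeneous targets \cite{MaS18}, and treated minimizers into general targets \cite{MaS23}. Kim, Nowak and Sire \cite{KNS} allowed measurable kernels and a right-hand side, again for spheres. For critical points into general targets, the known case is the quadratic one, $n=1$ and $s=\frac12$, due to Da Lio and Rivi\`ere \cite{DR}.

The situation for $s=1$ is similar. H\'elein \cite{He} settled $n=2$. For $n\ge3$, continuity is known for spheres and homogeneous targets \cite{Fu,St94,MY,TW}, and under additional regularity assumptions on the map \cite{MPS,MS24}. The general case is one of the two open problems surveyed in \cite{SS}.

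We remove the additional hypotheses in the whole range. Let $\pi$ be the nearest point projection onto $\Nn$.

\begin{theorem}\label{th:main}
Let $u:\Omega\to\Nn$ satisfy $E_s(u)<\infty$ and
\[
\frac{d}{dt}\Big|_{t=0}E_s\big(\pi(u+t\varphi)\big)=0\qquad\text{for all }\varphi\in C_0^\infty(\Omega,\R^N).
\]
Then $u$ is locally H\"older continuous in $\Omega$.
\end{theorem}

We use one notation for both cases. If $s<1$, let
\[
df(x,y)=f(x)-f(y),\qquad \ell=|x-y|,\qquad d\nu=\ell^{-2n}\,dx\,dy\ \text{ on }\Omega\times\Omega .
\]
If $s=1$, let $df=\nabla f$ and $d\nu=dx$, and read $y$ as $x$. Set $J(W)=|W|^{p-2}W$ and
\[
\pair{Lu}{\varphi}=\int J(du)\cdot d\varphi\,d\nu,\qquad \mu(A)=\int_{\{x\in A\}}|du|^p\,d\nu .
\]
A \emph{test function} is a bounded function of finite energy with compact support. Let $\Pi(Q)$ be the orthogonal projection onto $T_Q\Nn$ and $\Pi^\perp=I-\Pi$. Differentiating the energy and mollifying $\varphi$ gives the following.

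\begin{proposition}[Euler--Lagrange equation]
A critical point satisfies
\begin{equation}\label{eq:EL}
\pair{Lu}{\Pi(u)\varphi}=0\qquad\text{for all test functions }\varphi .
\end{equation}
\end{proposition}

Since $\mu$ is finite and absolutely continuous, Theorem~\ref{th:main} is a consequence of a uniform estimate.

\begin{theorem}\label{th:eps}
There are $\mu_0,\gamma_0,C>0$, depending only on $n,s,\Nn$, with the following property. If $u:\Omega\to\Nn$ has finite energy, satisfies \eqref{eq:EL} in a ball $B_R\subset\Omega$, and $\mu(B_R)\le\mu_0$, then
\[
[u]_{C^{\gamma_0}(B_{R/2})}\le CR^{-\gamma_0}\mu(B_R)^{1/p}.
\]
\end{theorem}

We do not determine the best exponent $\gamma_0$. Below the critical exponent, weakly harmonic maps can be discontinuous everywhere \cite{Ri95}. For $s=1$ and $n\ge3$, the antisymmetric structure which suffices in dimension two \cite{Ri07} does not imply continuity, by recent examples of Schlagenhauf \cite{Sch} and of Martino and Schikorra \cite{MS26}. Our proof uses in addition the dilation invariance of the variational problem.

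Several of our tools come from earlier work. Estimates below the natural exponent follow \cite{IS,St03,S15,S16}. The extraction of atoms and the concentration function are from Lions \cite{Li}. The cutoffs are in the spirit of Lipschitz truncation \cite{Le}. Pohozaev identities on necks go back to \cite{SU}, and the shifted functions $G_b$ are from \cite{DE}. The scale by scale projection in Section~\ref{s:flux} resembles the gauge of \cite{Tao}.

Section~\ref{s:sketch} explains the strategy. After fixing notation in Section~\ref{s:not}, we prove the main lemma in Section~\ref{s:main}. Its four ingredients are established in Sections~\ref{s:flux}--\ref{s:neck}.

\section{Sketch of the proof}\label{s:sketch}
The flux $T(B)$ through a ball $B$ is the pairing of $Lu$ with a bump function on $B$. Let $a(B)$ be a scale invariant seminorm of $u$, slightly weaker than the energy. H\"older continuity follows once $|T(B)|\le\delta a(B)^{p-1}$ for all balls and a small $\delta$.

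The equation gives $|T(B)|\le C\mu(B)$. Because $Lu$ is normal to $\Nn$, this improves to
\[
|T(B)|\le\Lambda\,\mu(B)^{1+\alpha}+\delta a(B)^{p-1}
\]
for some $\alpha>0$. We show that the best constant $\Lambda$ is zero.

Otherwise, blow up an almost extremal ball and normalize its flux to $1$. Since $1+\alpha>1$, diffuse energy carries no flux, and energy split into several pieces carries too little. So almost all the energy concentrates at one point. Zoom in on this point until a fraction $\theta$ of the energy has split off. At that scale the flux is at most about $(1-\theta)^\alpha$.

Between the two scales lies a neck, on which $u$ follows a curve parametrized by $\log|x|$. The curve can be very long, and the flux vector turns with it. But the length of this vector is tied to the conserved quantity of the dilation invariance. The energy left in the neck changes this quantity only by $O(\theta^{1+\alpha})$, which is a contradiction for small $\theta$.

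As $u$ is not known to be stationary, we derive the conservation law for a smooth comparison curve and transfer it to $u$ with a quadratic error.

\section{Preliminaries and Notation}\label{s:not}
Constants $C,c$ depend only on $n,s,\Nn$, unless we say otherwise. We put $p'=p/(p-1)$ and $\alpha=1/(2p)$, and write $(f)_B$ for the mean of $f$ on $B$.

We have $|\Pi^\perp(u(x))du|\le C|du|^2$ if $s<1$, and $\Pi^\perp(u)du=0$ if $s=1$. So \eqref{eq:EL} implies
\begin{equation}\label{eq:normal}
|\pair{Lu}{\varphi}|=|\pair{Lu}{\Pi^\perp(u)\varphi}|\le C\int|\Pi^\perp(u)\varphi|\,d\mu .
\end{equation}
For $0\le\zeta\le1$ let $Z=\min\{\zeta(x),\zeta(y)\}$, and let $\hat x\in\{x,y\}$ be the point where $\zeta$ is larger. Then
\begin{equation}\label{eq:prod}
|d(\zeta\varphi)-Z\,d\varphi|\le|d\zeta|\,|\varphi(\hat x)|,\qquad 0\le\zeta(x)-Z\le|d\zeta| .
\end{equation}

\subsection*{A bump function}
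Let $\psi$ be $|B_{1/4}|$ times the density of $\sum_{i\ge0}4^{-i}X_i$, where the $X_i$ are independent and uniform in $B_{1/4}$. Then $\psi$ is smooth and radial, $0\le\psi\le1$, $\psi=1$ on $B_{1/6}$, and $\psi=0$ outside $B_{1/3}$. The functions $\psi_{w,r}=\psi((\cdot-w)/r)$ satisfy
\begin{equation}\label{eq:refine}
\psi_{w,r}=4^n\fint_{B_{r/4}(w)}\psi_{w',r/4}\,dw' .
\end{equation}
Let $\tilde\psi_r=r^{-n}\psi_{0,r}/\int\psi$ and $dV=r^{-n-1}dw\,dr$. Integrating $\partial_r(\tilde\psi_r*\tilde\psi_r*f)$ gives
\begin{equation}\label{eq:cald}
f=\tilde\psi_R*\tilde\psi_R*f+\int_{\{r<R\}}g_f(w,r)\,\psi_{w,r}\,dV,\qquad g_f=-\frac{2r\,\partial_r\tilde\psi_r*f}{\int\psi},
\end{equation}
with local convergence in $W^{s,p}$. Here $|g_f(w,r)|\le C\fint_{B}|f-(f)_B|$ for $B=B_r(w)$.

\subsection*{The seminorm}
Let $B=B_r(w)$. If $s<1$, put $\beta=s(1-s)/20$, $q_*=\infty$, $\Delta=\max\{\ell/r,r/\ell\}$ and
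\[
a(B)^p=\int_{\{x\in B\}}|du|^p\Delta^{-\beta}\,d\nu .
\]
If $s=1$, put $\beta=1$, $q=n-\sigma$, $q_*=q/(1-\sigma)>n$ and
\[
a(B)=r\Big(\fint_B|\nabla u|^q\Big)^{1/q},
\]
where $\sigma\in(0,\frac12)$ is fixed in Lemma~\ref{la:decay}. We also write $a(w,r)$. In both cases $\fint_B|u-(u)_B|\le Ca(B)$ and $a(B)^p\le C\mu(B)$. Also $a(B')\le Ca(B)$ if $B'\subset B$ have comparable radii.

\begin{lemma}
For $B=B_r(w)$ and any $\varphi$,
\begin{equation}\label{eq:test}
\int_{\{x\in B\}}|du|^{p-1}|d\varphi|\,d\nu\le Ca(B)^{p-1}\big(\|\varphi\|_\infty+r^{1-n/q_*}\|\nabla\varphi\|_{q_*}\big).
\end{equation}
If $s<1$, $p_0\in\{p-1,p-\frac12\}$ and $\tau=\log(|x-x_0|/|y-x_0|)$ for some $x_0$, then
\begin{equation}\label{eq:hold}
\int_{\{x\in B\}}|du|^{p_0}\min\{1,\ell/r\}\,\Delta^{3\beta}e^{\beta|\tau|}\,d\nu\le Ca(B)^{p_0}.
\end{equation}
\end{lemma}
\begin{proof}
For $s=1$, \eqref{eq:test} is H\"older's inequality. For $s<1$ it follows from \eqref{eq:hold}. To prove \eqref{eq:hold}, use H\"older's inequality with $P=p/(p-p_0)\in\{p,2p\}$. Since $e^{|\tau|}\le1+\ell/|x-x_0|+\ell/|y-x_0|$ and $\beta P<n$, the integral of $e^{\beta P|\tau|}$ over $\{x\in B,\ \varrho\le\ell\le2\varrho\}$ is at most $C(r/\varrho)^n\Delta^{\beta P}$. The sum of $(r/\varrho)^n\min\{1,\varrho/r\}^P\Delta^{5\beta P}$ over dyadic $\varrho$ converges by the choice of $\beta$.
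\end{proof}

\begin{definition}[Flux]
If $s<1$, let $\mathcal T=\{\xi\psi:\xi\in\R^N,\ |\xi|\le1\}$. If $s=1$, let $\mathcal T$ consist of all $\varphi\in W^{1,q_*}_0(B_{1/3},\R^N)$ with $|\varphi|\le1$ and $\|\nabla\varphi\|_{q_*}\le\|\nabla\psi\|_{q_*}$. For $B=B_r(w)$ set
\[
T(B)=T(w,r)=\pair{Lu}{\psi_{w,r}}\in\R^N,\qquad T^*(B)=\sup_{\varphi\in\mathcal T}\pair{Lu}{\varphi((\cdot-w)/r)} .
\]
\end{definition}
Then $|T(B)|\le T^*(B)\le Ca(B)^{p-1}$, and $\mathcal T$ is compact in $C^0$. All these quantities are invariant under translations and dilations of the domain.

\section{The Main Lemma}\label{s:main}
Let $\delta_0$ and $\gamma$ be the constants of Lemma~\ref{la:decay}.

\begin{lemma}\label{la:main}
There are $\delta\in(0,\delta_0]$ and $\mu_0>0$ such that, under the hypotheses of Theorem~\ref{th:eps}, $T^*(B)\le\delta a(B)^{p-1}$ for all balls $B\subset B_R$.
\end{lemma}

Lemma~\ref{la:decay} with $m=0$ then gives $a(x,r)\le C(r/R)^{\gamma/(p-1)}\mu(B_R)^{1/p}$ for $x\in B_{R/2}$ and $r\le R/2$. Theorem~\ref{th:eps} follows from Campanato's criterion.

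\begin{proof}[Proof of Lemma~\ref{la:main}]
We fix a small $\theta>0$ and then a much smaller $\delta$, as specified at the end. No constant $C$ below depends on them. Suppose that the claim fails for solutions $u_k$ with $\mu_k(B_{R_k})\to0$.

\emph{Step 1: normalization.} Let $\Lambda_k>0$ be the least constant such that
\[
T^*(B)\le\Lambda_k\,\mu_k(B)^{1+\alpha}+\delta a(B)^{p-1}\qquad\text{for all }B\subset B_{R_k}.
\]
By Lemma~\ref{la:apriori}, $\Lambda_k\le C$ for large $k$. Choose a ball on which the reverse inequality holds strictly with $(1-\delta)\Lambda_k$, and rescale it to $B_1$. Define
\[
\eps_k^{p-1}=\Lambda_k\mu_k(B_1)^{1+\alpha}+\delta a(B_1)^{p-1},\quad U_k=\frac{u_k}{\eps_k},\quad m_k=\Big(\frac{\Lambda_k}{\eps_k^{p-1}}\Big)^{\frac1{1+\alpha}}\mu_k|_{B_1}.
\]
Then $\eps_k\to0$ and $m_k(\R^n)\le1$. From now on $a$, $T$ and $T^*$ refer to $U_k$. We have $T^*(B_1)\ge1-\delta$ and $a(B_1)^{p-1}\le1/\delta$. For $x\in B_{1/2}$ and $r\le\frac12$,
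\begin{align}
T^*(B_r(x))&\le m_k(B_r(x))^{1+\alpha}+\delta a(x,r)^{p-1},\label{eq:H1}\\
a(x,r)^{p-1}&\le C\delta^{-1}r^\gamma+C\sup_{r\le\varrho\le1/2}(r/\varrho)^\gamma\,m_k(B_\varrho(x))^{1+\alpha},\label{eq:H2}
\end{align}
the second line by Lemma~\ref{la:decay}.

We call a sequence \emph{normalized on} $O$, where $O=B_{1/2}$ or $O=\R^n$, if $\eps_k\to0$, $m_k(\R^n)\le1$, and the following holds for each compact $K\subset O$ and large $k$: the map $\eps_kU_k$ solves \eqref{eq:EL} in a ball containing the $\frac12$-neighbourhood of $K$, and \eqref{eq:H1}, \eqref{eq:H2} hold for $x\in K$. We pass to subsequences freely.

\emph{Step 2: one atom.} By Lemma~\ref{la:atoms}, $m_k\rightharpoonup\bar m$ and $LU_k$ converges to a sum of point masses $\Phi_x$, with $|\Phi_x|\le(1+C\delta)\bar m(\{x\})^{1+\alpha}$. Since $\mathcal T$ is compact,
\[
1-\delta\le\sum_{|x|\le1/3}|\Phi_x|\le(1+C\delta)\max_{|x|\le1/3}\bar m(\{x\})^\alpha .
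\]
So there is $x_*$ with $|x_*|\le\frac13$ and
\begin{equation}\label{eq:top}
\bar m(\{x_*\})\ge1-C\delta,\qquad\sum_{x\ne x_*}|\Phi_x|\le C\delta,\qquad|\Phi_{x_*}|\ge1-C\delta .
\end{equation}

\emph{Step 3: the scale at which it splits.} Let $r_k$ be the least radius for which some ball $B_{r_k}(x_k)$ has $m_k$-measure at least $1-\theta$. It is positive, as $m_k$ is absolutely continuous. Since $C\delta<\theta<\frac14$, we have $r_k\to0$ and $x_k\to x_*$.

Rescaling $B_{r_k}(x_k)$ to $B_1$ gives a sequence normalized on $\R^n$. Indeed, the new radii $\varrho>\frac12$ contribute at most $Cr^\gamma$ to \eqref{eq:H2}. By minimality of $r_k$, each atom of the new limit measure has mass at most $1-\theta$. By Lemma~\ref{la:atoms}, the new limit flux has total variation at most $(1+C\delta)(1-\theta)^\alpha$.

\emph{Step 4: contradiction.} Let $r_k^\pm$ be the radii of Lemma~\ref{la:neck}. By \eqref{eq:top} and Step 3,
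\[
\liminf_k|T(x_k,r_k^+)|\ge1-C\delta,\qquad\limsup_k|T(x_k,r_k^-)|\le(1+C\delta)(1-\theta)^\alpha .
\]
Hence Lemma~\ref{la:neck} gives
\[
(1+C\delta)^{p'}(1-\theta)^{\alpha p'}\ge(1-C\delta)^{p'}-C\theta^{1+\alpha}.
\]
This is false if we first choose $\theta$ with $(1-\theta)^{\alpha p'}<1-2C\theta^{1+\alpha}$, and then choose $\delta$ small.
\end{proof}

\section{An a priori estimate for the flux}\label{s:flux}
\begin{lemma}\label{la:apriori}
If $u$ solves \eqref{eq:EL} in $B$ and $\mu(B)$ is small, then
\[
T^*(B)\le C\mu(B)^{1+\alpha}+C\mu(B)^\alpha a(B)^{p-1}.
\]
\end{lemma}
\begin{proof}
Let $B=B_1$. Put $b=a$ if $s<1$. If $s=1$, define $b$ like $a$, with exponent $n-\frac12$ in place of $q$. For $B'\subset B$ let $Q_{B'}=\pi((u)_{B'})$ and $\Pi_{B'}=\Pi(Q_{B'})$. Note that $|u-Q_{B'}|\le2|u-(u)_{B'}|$ and $b(B')\le C\mu(B)^{1/p}$.

\emph{Normal part.} We claim
\begin{equation}\label{eq:npart}
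|\Pi^\perp_{B'}T(B')|\le Cb(B')^{p-1/2}.
\end{equation}
If $s=1$, then $|\Pi^\perp_{B'}du|\le C|u-Q_{B'}||du|$, and the H\"older and Sobolev--Poincar\'e inequalities give the bound $Cb^n$. If $s<1$, then $|\Pi^\perp_{B'}du|\le C(|u(x)-Q_{B'}|+|du|^{1/2})|du|$, and by symmetry we may assume $x\in B'$. The first term gives $Ca^p$, by H\"older's inequality and $\fint_{B'}|u-Q_{B'}|^p\le Ca^p$. The second gives $Ca^{p-1/2}$ by \eqref{eq:hold}.

\emph{Tangential part.} Let $f(w,r)=|\Pi_{B'}T(B')|$ for $B'=B_r(w)$. For $B''=B_{r/4}(w')$ with $|w'-w|<r/4$ we have
\[
\Pi_{B'}T(B'')=\Pi_{B'}\Pi_{B''}T(B'')+(\Pi_{B'}-\Pi_{B''})\Pi_{B''}^\perp T(B''),
\]
and $|\Pi_{B'}-\Pi_{B''}|\le Cb(B')$. So \eqref{eq:refine} and \eqref{eq:npart} yield
\[
f(w,r)\le4^n\fint_{B_{r/4}(w)}f(w',r/4)\,dw'+Cb(w,r)^{p+1/2}.
\]
Iterate this with $r_i=4^{-i}$. After $i\ge1$ steps the centres lie in $B_{1/3}$ and carry a weight of density at most $Cr_i^{-n}$. Thus, for every $k\ge1$,
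\[
f(0,1)\le C\int_{B_{1/3}}f(w,r_k)\frac{dw}{r_k^n}+C\mu(B)^{1+\alpha}+C\sum_{i\ge1}\int_{B_{1/3}}b(w,r_i)^{p+1/2}\frac{dw}{r_i^n}.
\]
By \eqref{eq:normal}, $f(w,r)\le C\int_{B'}|u-Q_{B'}|\,d\mu$. Almost every point is a Lebesgue point of $u$, and $\mu$ is absolutely continuous. So the first integral tends to $0$ as $k\to\infty$, by dominated convergence.

The last sum is at most $C\mu(B)^{1+\alpha}$. For $s<1$, use $b^{1/2}\le C\mu(B)^\alpha$, Fubini's theorem, and the bound $\sum_i\Delta^{-\beta}\le C$. For $s=1$, let $\mathcal M$ be the maximal operator and $M=(\mathcal M(1_B|\nabla u|^{n-1/2}))^{1/(n-1/2)}$. Then
\begin{equation}\label{eq:bM}
b(w,r)\le C\min\{rM(w),\ \mu(B)^{1/n}\},
\end{equation}
so the sum is at most $C\mu(B)^\alpha\int M^n\le C\mu(B)^{1+\alpha}$.

The same argument applies to every $B'\subset B$. Therefore
\begin{equation}\label{eq:Tapr}
|T(B')|\le C\mu(B')^{1+\alpha}+Cb(B')^{p-1/2}.
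\end{equation}
This proves the lemma for $s<1$.

\emph{General test functions for $s=1$.} Expand $\varphi\in\mathcal T$ by \eqref{eq:cald} with $R=\frac13$. Only balls inside $B$ occur. The first term is a bounded superposition of the $\psi_{w,1/3}$, so \eqref{eq:Tapr} covers it. In the second term, $|g_\varphi|\le Cr^{1-n/q_*}$ and $|g_\varphi|\le Cr\mathcal M(\nabla\varphi)(w)$. The first bound gives
\[
\int|g_\varphi|\,\mu(B_r(w))^{1+\alpha}\,dV\le C\mu(B)^{1+\alpha}.
\]
The second bound and \eqref{eq:bM} give
\[
\int|g_\varphi|\,b^{n-1/2}\,dV\le C\mu(B)^\alpha\int\mathcal M(\nabla\varphi)M^{n-1}\,dw\le C\mu(B)^\alpha a(B)^{n-1},
\]
by the maximal theorem, since $q>n-\frac12$.
\end{proof}

\section{From the flux to the seminorm}\label{s:decay}
The next lemma uses neither the equation nor the target.

\begin{lemma}\label{la:decay}
There are $\delta_0>0$ and $0<\gamma\le\min\{1,n/p'\}$ with the following property. Let $u:\Omega\to\R^N$ have finite energy, let $m$ be a finite measure, and assume $T^*(B)\le m(B)^{1+\alpha}+\delta_0a(B)^{p-1}$ for all $B\subset B_R(x)\subset\Omega$. Then for $r_0\le R$,
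\[
a(x,r_0)^{p-1}\le C\Big(\frac{r_0}R\Big)^\gamma a(x,R)^{p-1}+C\sup_{r_0\le\varrho\le R}\Big(\frac{r_0}\varrho\Big)^\gamma m(B_\varrho(x))^{1+\alpha}.
\]
\end{lemma}
\begin{proof}[Proof for $s<1$]
Let $B_R(x)=B_1$, $A=a(B_1)$, and without loss of generality $r_0\le\frac1{16}$. For a small $\sigma\le\beta/12$ put
\[
\omega_0(w,r)=\Big(\frac{rr_0}{(r+r_0+|w|)^2}\Big)^\sigma,\qquad\chi(w,r)=\big(\tfrac14-|w|-r\big)_+,\qquad\omega=\omega_0\chi .
\]
Let $I=\int\omega(x,\ell)|du|^pd\nu<\infty$ and $\mathcal D=\{|w|\le\frac12,\ r\le\frac14\}$. The constants $C$ are independent of $\sigma$. Separating $\ell\le\frac18$ and $\ell>\frac18$, we see that
\begin{equation}\label{eq:d0}
a(0,r_0)^p\le CI+Cr_0^\sigma A^p .
\end{equation}

If $x$ or $y$ lies in $B_r(w)$, then $\omega_0(x,\ell)$ and $\omega_0(w,r)$ differ by a factor of at most $(9\Delta^3)^\sigma$, and $|\chi(x,\ell)-\chi(w,r)|\le C(r\Delta)^{2\beta}$. As $\omega_0(w,r)\le(r_0/r)^\sigma$, we get
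\begin{equation}\label{eq:d1}
|\omega(x,\ell)-\omega(w,r)|\le C\Delta^{3\beta}\big(\sigma\,\omega(w,r)+r_0^\sigma r^{3\beta/2}\big).
\end{equation}
If $x\in B_r(w)$, we also have $\chi(w,r)\le\chi(x,\ell)+\min\{1,\ell\}$. So Fubini's theorem gives
\begin{equation}\label{eq:d2}
\int_{\mathcal D}\omega\,a^p\,dV\le CI+Cr_0^\sigma A^p,\qquad\int_{\mathcal D}r^{3\beta/2}a^p\,dV\le CA^p .
\end{equation}

Write $I=\int\omega(x,\ell)J(du)\cdot du\,d\nu$ and expand the last factor by \eqref{eq:cald} with $R=\frac14$. The first term of the expansion is $CA$-Lipschitz on $B_{1/4}$, so by \eqref{eq:hold} it contributes at most $Cr_0^\sigma A^p$. The second term contributes
\[
\int_{\mathcal D}g_u(w,r)\cdot\int\omega(x,\ell)J(du)\,d\psi_{w,r}\,d\nu\,dV,\qquad|g_u|\le Ca .
\]
Replace $\omega(x,\ell)$ by $\omega(w,r)$, and estimate the difference by \eqref{eq:d1} and \eqref{eq:hold}. With \eqref{eq:d2}, the hypothesis and Young's inequality, we obtain
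\begin{align*}
I&\le C\int_{\mathcal D}\omega\,a\,|T|\,dV+C\sigma I+Cr_0^\sigma A^p\\
&\le C(\sigma+\delta_0)I+Cr_0^\sigma A^p+C_\sigma\int_{\mathcal D}\omega_0\,m(B_r(w))^{(1+\alpha)p'}\,dV .
\end{align*}
Fix $\sigma$ and $\delta_0$ so that the first term is absorbed.

On the part of $\mathcal D$ where $\varrho/2\le r+r_0+|w|<\varrho$, we have $\omega_0\le C(r_0/\varrho)^\sigma(r/\varrho)^\sigma$. This part contributes at most $C_\sigma(r_0/\varrho)^\sigma m(B_\varrho\cap B_1)^{(1+\alpha)p'}$. Sum over $\varrho=2^ir_0$ and use \eqref{eq:d0}. The claim follows for any $\gamma<\sigma/p'$.
\end{proof}

\begin{proof}[Proof for $s=1$]
We use the stability of the Hodge decomposition \cite[Theorem 3]{IS}: for small $\sigma>0$ and $v\in W_0^{1,q}(B_{1/3},\R^N)$ there is $\varphi\in W_0^{1,q_*}(B_{1/3},\R^N)$ with
\[
\big\||\nabla v|^{-\sigma}\nabla v-\nabla\varphi\big\|_{q_*}\le C\sigma\|\nabla v\|_q^{1-\sigma},
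\]
where $C$ is independent of $\sigma$. Take $v=\psi(u-\bar u)$, where $\bar u$ is the mean of $u$ on $B_1\setminus B_{1/6}$. Put $I(r)=\int_{B_r}|\nabla u|^q$. By Poincar\'e's inequality, $\int_{B_1\setminus B_{1/6}}|\nabla v|^q\le C(I(1)-I(\frac16))$. By Morrey's inequality, $\varphi\in C_\sigma I(1)^{1/q_*}\mathcal T$. Pairing $J(\nabla u)$ with $|\nabla v|^{-\sigma}\nabla v$ therefore gives
\[
I(\tfrac16)\le C\big(I(1)-I(\tfrac16)\big)+C\sigma I(1)+C_\sigma I(1)^{1/q_*}T^*(B_1).
\]
Use Young's inequality and the hypothesis, and fill the hole. For small $\sigma$ and $\delta_0=\delta_0(\sigma)$ we get
\[
I(\tfrac16)\le\lambda I(1)+C_\sigma m(B_1)^{(1+\alpha)q/(n-1)},
\]
with $\lambda<1$ independent of $\sigma$. Now $a(0,r)^q$ is a constant multiple of $r^{-\sigma}I(r)$. Fix $\sigma$ with $6^\sigma\lambda<1$ and iterate the rescaled inequality.
\end{proof}

\section{Concentration of the flux}\label{s:atoms}
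Let $(U_k,m_k,\eps_k)$ be normalized on $O$. We often drop the index $k$. We assume that $r_*:=\delta^{1/\gamma}\le\frac1{20}$.

\begin{lemma}[Cutoff]\label{la:cut}
Let $K\subset O$ be compact and $\varrho:K\to(0,r_*]$. There are countably many disjoint balls $B_l=B_{r_l}(x_l)$, with $x_l\in K$ and $r_l\le\varrho(x_l)$, such that
\[
\lambda_l:=(r_l/\varrho(x_l))^\gamma\le m(B_l)^{1+\alpha},\qquad a(6B_l)^{p-1}\le C\lambda_l ,
\]
and $|U(x)-(U)_{B_{\varrho(x)}(x)}|\le C$ for almost every $x\in K\setminus\bigcup5B_l$.
\end{lemma}
\begin{proof}
Let $r(x)$ be the supremum of all $r\le\varrho(x)$ with $m(B_r(x))^{1+\alpha}\ge(r/\varrho(x))^\gamma$, and $r(x)=0$ if there is none. Since $m(\R^n)\le1$, the opposite inequality holds for all $r>r(x)$. So \eqref{eq:H2} gives $a(x,r)^{p-1}\le C(r/\varrho(x))^\gamma$ for $r(x)<r\le\frac12$. Apply Vitali's lemma to the balls $B_{r(x)}(x)$ with $r(x)>0$. At the uncovered points $r(x)=0$, and we sum the mean oscillations over dyadic radii.
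\end{proof}

Let $0\le\zeta_l\le1$ be $r_l^{-1}$-Lipschitz, equal to $0$ on $5B_l$ and to $1$ outside $6B_l$. Put $\zeta=\inf_l\zeta_l$. Then $|d\zeta|\le\sum|d\zeta_l|$, and \eqref{eq:test} gives
\begin{equation}\label{eq:cost}
\sum_l\int|dU|^{p-1}|d\zeta_l|\,d\nu\le C\sum_l\lambda_l\le C\,m\Big(\bigcup_l B_l\Big)^{1+\alpha}.
\end{equation}
By \eqref{eq:cost} and dominated convergence, we may use $\zeta$ to cut off test functions: approximate it by the Lipschitz functions $\min_{l\le l_0}\zeta_l$.

\begin{lemma}\label{la:atoms}
Along a subsequence, $m_k\rightharpoonup\bar m$, and there are $\Phi_x\in\R^N$, $x\in O$, with
\[
|\Phi_x|\le(1+C\delta)\,\bar m(\{x\})^{1+\alpha},\qquad\pair{LU_k}{\varphi_k}\to\sum_x\Phi_x\cdot\varphi(x).
\]
The convergence holds whenever $\varphi_k\to\varphi$ uniformly, $\|\nabla\varphi_k\|_{q_*}$ is bounded, and the supports lie in a fixed compact set $K\subset O$.
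\end{lemma}
\begin{proof}
By \eqref{eq:test} and \eqref{eq:H2}, we may assume that $LU_k$ converges to a distribution $\Phi$. We claim that for $\varphi_k$ as above and every open $O'$ with $K\subset O'\subset O$,
\begin{equation}\label{eq:meas}
\limsup_k|\pair{LU_k}{\varphi_k}|\le C\,\bar m(O')^{1+\alpha}\limsup_k\|\varphi_k\|_\infty .
\end{equation}
It suffices to treat $\varphi_k\xi$, where $0\le\varphi_k\le1$ and $\xi$ is a unit vector. Apply Lemma~\ref{la:cut} with a constant $\varrho$, so small that $\varrho^{1-n/q_*}\|\nabla\varphi_k\|_{q_*}\le1$ and the closed $\varrho$-neighbourhood of $K$ lies in $O'$. Put $S=\sum\lambda_l$, so that $\limsup_k S\le\bar m(O')^{1+\alpha}$.

Let $\zeta'=\min\{\zeta,\varphi_k\}$. The function $\varphi_k-\zeta'$ vanishes outside $\bigcup6B_l$. So \eqref{eq:test} and \eqref{eq:cost} give $|\pair{LU}{\varphi_k-\zeta'}|\le CS$.

Next put
\[
I=\int|dU|^p\min\{\zeta'(x),\zeta'(y)\}\,d\nu,\qquad E=\eps\int|dU|^p\zeta'(x)\,d\nu .
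\]
For $s=1$ we have $E=\eps I$. For $s<1$ we use $\eps|dU|\le C$, \eqref{eq:prod}, \eqref{eq:cost} and \eqref{eq:hold} to get
\[
E\le\eps I+CS+C\eps^{1/2}\int|dU|^{p-1/2}|d\varphi_k|\,d\nu\le\eps I+CS+o(1).
\]
By \eqref{eq:normal}, $|\pair{LU}{\zeta'v}|\le CE\sup_{\{\zeta'>0\}}|v|$. By Lemma~\ref{la:cut} and \eqref{eq:H2}, there are constants $c_k$ such that $U-c_k$ is bounded on $\{\zeta'>0\}$, uniformly in $k$. Taking $v=U-c_k$ and using \eqref{eq:prod}, we find $I\le C'(1+E)$ with $C'$ independent of $k$. Hence $I$ is bounded and $E\le CS+o(1)$. Taking $v=\xi$ now proves \eqref{eq:meas}.

By \eqref{eq:meas}, $\Phi$ is a measure, $\pair{LU_k}{\varphi_k}\to\int\varphi\,d\Phi$, and $|\Phi|(A)\le C\bar m(A)^{1+\alpha}$ for Borel sets $A$. Splitting the non-atomic part of $\bar m$ into many pieces of equal mass shows that $\Phi$ is carried by the atoms of $\bar m$. Finally, $\Phi_x=\lim_{r\to0}\lim_kT(x,r)$. Insert \eqref{eq:H2} into \eqref{eq:H1}, and let $k\to\infty$ and then $r\to0$. This gives the bound for $|\Phi_x|$.
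\end{proof}

\section{Conservation of the flux along a neck}\label{s:neck}
\begin{lemma}\label{la:neck}
For every sufficiently small $\theta>0$ there is $M=M(\theta)$ with the following property. Let $(U_k,m_k,\eps_k)$ be the sequence from Step 1 of Section~\ref{s:main}. Let $x_k\in B_{2/5}$ and $r_k\to0$ satisfy $m_k(\R^n\setminus B_{r_k}(x_k))\le\theta$. Then for large $k$ there are $r_k^-\in[r_k,Mr_k]$ and $r_k^+\in[r_*/M,r_*]$ such that $|T(x_k,r_k^+)|\ge\frac34$ implies
\[
|T(x_k,r_k^-)|^{p'}\ge|T(x_k,r_k^+)|^{p'}-C\theta^{1+\alpha}.
\]
\end{lemma}

\subsection{The Hamiltonian}
Move $x_k$ to the origin. Put $t=\log|x|$, $t'=\log|y|$ and $\vartheta=x/|x|$, and let $\tau=dt$ be the operator $d$ applied to the function $t$. Dots denote derivatives in $t$.

If $s<1$, then $\tau=t-t'$ and
\[
d\nu=\Kk\,dt\,d\vartheta\,dt'\,d\vartheta',\qquad\Kk=(2\cosh\tau-2\vartheta\cdot\vartheta')^{-n}.
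\]
The function $\Kk_0(\tau)=\int\Kk\,d\vartheta'$ is even. It is $O(|\tau|^{-1-n})$ near $0$ and $O(e^{-n|\tau|})$ at infinity. Since $p>n$,
\begin{equation}\label{eq:mom}
\int|\tau|^pe^{|\tau|/2}\Kk_0(\tau)\,d\tau<\infty .
\end{equation}
If $s=1$, conformal invariance lets us compute $d$ and $\nu$ in the product metric of $\R\times\mathbb S^{n-1}$. Then $t'=t$ and $|\tau|=1$.

Apply Lemma~\ref{la:cut} on $K=\{2r_k\le|x|\le r_*\}$ with $\varrho(x)=|x|/100$. Then $\sum\lambda_l\le\theta^{1+\alpha}$. By \eqref{eq:H2}, $a(x,r)\le C$ for $|x|\le r_*$ and $r\le2r_*$. Hence
\begin{equation}\label{eq:growth}
|U(x)-U(y)|\le C(1+|t-t'|)\qquad\text{for a.e. }x,y\in K\cap\{\zeta>0\}.
\end{equation}

For a smooth function $\phi(t)$ with compactly supported derivative, define
\[
\Hh_\phi(U)=\begin{cases}\frac1p|dU|^p\big(\dot\phi(t)+\dot\phi(t')+d\phi\;\partial_\tau\log\Kk\big),&s<1,\\[2pt]
\dot\phi\,\big(\frac1n|dU|^n-|dU|^{n-2}|\partial_tU|^2\big),&s=1.\end{cases}
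\]
The bracket in the first line is bounded, because $|\partial_\tau\log\Kk|\le n|\coth(\tau/2)|$. For integers $j$ let $\psi_j=\psi_{0,e^j}$, which is a function of $t$. Put $T_j=T(0,e^j)$ and
\[
H_j=\int_{\{x,y\in K\}}\Hh_{\psi_j}(U)\min\{\zeta(x),\zeta(y)\}\,d\nu .
\]
Let $D_j$ be the distance from $j$ to the complement of $[\log2r_k,\log r_*]$. With a small constant $c>0$, set
\[
e_j=\sum_l\lambda_le^{-c|\log|x_l|-j|}+e^{-cD_j}+\eps^{p+1}.
\]

\begin{lemma}\label{la:ham}
There are $c,c_1>0$ and an increasing function $\omega$ with $\omega(0+)=0$, depending only on $n,s,\Nn$, such that for small $\theta,\eps$ and $D_j\ge10$,
\[
|H_{j+1}-H_j|\le Ce_j,\qquad\big|H_j-c_1|T_j|^{p'}\big|\le\omega(e_j).
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{la:neck}]
Let $M_0$ be large. Since $\sum\lambda_l\le1$, we find for large $k$ integers $j^-<j^+$, one near each end of the neck, with $M_0\le D_{j^\pm}\le2M_0$ and $e_{j^\pm}\le C/M_0$. Choose $M_0$ so that $\omega(C/M_0)+e^{-cM_0}\le\theta^{1+\alpha}$, and put $r_k^\pm=e^{j^\pm}$.

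We have
\[
\sum_{j\le j^+}|T_j|^{p'}\le C\eps^{-p}\mu_k(B_1)\le C\eps^{-p}.
\]
For $s<1$ this follows from $|T_j|^{p'}\le Ca(0,e^j)^p$ and Fubini's theorem. For $s=1$ it holds because the $\nabla\psi_j$ have disjoint supports.

Assume $|T_{j^+}|\ge\frac34$. Let $j^-\le j<j^+$, and suppose that $|T_i|\ge\frac12$ for $j<i\le j^+$. Then $j^+-j\le C\eps^{-p}$, so for large $k$
\[
\sum_{i=j}^{j^+}e_i\le C\theta^{1+\alpha}+Ce^{-cM_0}+C\eps\le C\theta^{1+\alpha}.
\]
Lemma~\ref{la:ham} gives
\[
c_1|T_j|^{p'}\ge c_1|T_{j^+}|^{p'}-C\theta^{1+\alpha}-\omega(e_j).
\]
As $e_j\le C\theta^{1+\alpha}$, this implies $|T_j|\ge\frac12$ for small $\theta$. By downward induction the inequality holds for $j=j^-$, where $\omega(e_{j^-})\le\theta^{1+\alpha}$.
\end{proof}

\subsection{Proof of Lemma~\ref{la:ham}}
For $b,v\ge0$ let $G_b^\circ(v)=(b+v)^{p-2}v$ and $G_b(v)=vG_b^\circ(v)$. We use the standard inequalities
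\[
(J(W+w)-J(W))\cdot w\ge C^{-1}G_{|W|}(|w|),\qquad|J(W+w)-J(W)|\le CG^\circ_{|W|}(|w|).
\]
Since $G_b^\circ$ is increasing, $G_b^\circ(v)v'\le G_b(v)+G_b(v')$. Moreover $G_b$ is comparable to a convex function, so Jensen's inequality holds up to a constant. Finally, $G_{\lambda b}(\lambda v)=\lambda^pG_b(v)$ for $\lambda>0$, and $G_b(\lambda v)\le\lambda^{p+2}G_b(v)$ for $\lambda\ge1$.

Dilate so that $j=0$. Let $\kappa\le\beta/4$ be a small constant, fixed in Step 4, and let $c=\kappa/2$. Put
\[
R_*=(\log\eps)^2,\qquad R=\lfloor\min\{R_*,D_0\}\rfloor-4 .
\]
Then $e^{-cR}\le Ce_0$, and $\eps R_*^C\to0$ for every $C$. Let $\zeta_R=\min\{\zeta,\chi(t)\}$, where $\chi$ is a $2$-Lipschitz cutoff equal to $1$ for $|t|\le R+\frac12$ and to $0$ for $|t|\ge R+1$. From now on $Z=\min\{\zeta_R(x),\zeta_R(y)\}$. Constants may depend on $\kappa$, except for those denoted by $C_*$.

\emph{Step 1: the cost of the cutoff.} Over the pairs with at least one point in $\{|t|\le R+1\}$,
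\begin{equation}\label{eq:source}
\int\big(|dU|^{p-1}+|\tau|^{p-1}\big)\big(|d\zeta_R|+(1-Z)\min\{1,|\tau|\}\big)e^{\beta|\tau|/2-c|t|}\,d\nu\le Ce_0 .
\end{equation}
Indeed, apply \eqref{eq:hold}, or \eqref{eq:test} if $s=1$, to the functions $U$ and $t$ on $6B_l$. For both we have $a(6B_l)^{p-1}\le C\lambda_l$; for $t$ this uses $\gamma\le n/p'$. So $B_l$ contributes at most $C\lambda_le^{-c|\log|x_l||}$.

The cutoff $\chi$ affects only pairs with $\max\{|t|,|t'|\}\ge R$. Cover each slab $\{|t-i|\le1\}$ by boundedly many balls on which $a\le C$. The same estimates bound the contribution of $\chi$ by $C\sum_{|i|\le R+1}e^{-c|i|}e^{-\beta(R-|i|)/4}\le Ce^{-cR}$.

\emph{Step 2: a comparison curve.} For $|i|\le R$ let $A_i=\{|t-i|\le\frac14,\ \zeta=1\}$. For small $\theta$, the $dt\,d\vartheta$-measure of $A_i$ is bounded below. Let $Q$ be the value of $u=\eps U$ at a generic point of $A_0$. Let $\Psi$ parametrize $\Nn$ near $Q$ as a graph over $T_Q\Nn$, and put $Y=\Pi(Q)(U-Q/\eps)$. By \eqref{eq:growth}, on $\{\zeta_R>0\}$ we have $|Y|\le C(1+|t|)$ and $u=\Psi(\eps Y)$.

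Thus $\frac1p|dU|^p=F(Y(x),dY)$ where $Z>0$, with
\[
F(X,W)=\frac1p\Big|\int_0^1D\Psi(\eps X-\eps\varsigma W)W\,d\varsigma\Big|^p
\]
if $s<1$, and $F(X,W)=\frac1p|D\Psi(\eps X)W|^p$ if $s=1$. We have $F=\frac1p|W|^p+F_1$, where
\begin{equation}\label{eq:F1}
|\partial_X^i\partial_W^jF_1|\le C\eps R_*|W|^{p-j}\qquad(i+j\le3,\ W\ne0).
\end{equation}
This holds for $|X|\le CR_*$, provided also $|W|\le CR_*$ if $s<1$. Likewise, in these coordinates $\Hh_\phi$ is a $p$-homogeneous function of $W$ plus a term satisfying \eqref{eq:F1}. Primes denote variations, for example $F'(Y)[\varphi]=\partial_XF\,\varphi(x)+\partial_WF\,d\varphi$.

Lemma~\ref{la:curve} provides curves $\Gamma(t)$, close to $X_0+\xi t$, which solve the equation up to an error $f=O(\eps^{p+1})$. Put $z=Y-\Gamma$ and $z_i=\fint_{A_i}z$. Let $\bar z(t)=z_i$, where $i\in[-R,R]$ is the integer nearest to $t$. Let $\eta(t)=e^{-\kappa\min\{|t|,R\}}$. We choose $|X_0|,|\xi|\le C$ so that
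\begin{equation}\label{eq:moments}
z_0=0,\qquad\int\dot\eta\,\bar z\,dt=0 .
\end{equation}
For $\Gamma=X_0+\xi t$, this is a triangular linear system with bounded data. It is uniformly invertible, since $\int\dot\eta=0$ and the mean of $t$ on $A_i$ is within $\frac14$ of $i$. The true system is a continuous perturbation of size $\eps R_*^C$, so Brouwer's theorem solves it. Note that $|z|\le C(1+|t|)$ on $\{\zeta_R>0\}$, and that $|d\Gamma|$ is within a factor $2$ of $b:=|\xi||\tau|$.

Let $\varphi$ be bounded, locally of finite energy, and such that $|\varphi|\le Ce^{-c|t|}$ on $\{\zeta_R>0\}$. Test \eqref{eq:EL} with $\zeta_RD\Psi(\eps Y)\varphi$, where $D\Psi$ is cut off in $\Nn$ away from $Q$. Test \eqref{eq:res} with $\zeta_R\varphi$. By \eqref{eq:prod} and \eqref{eq:source},
\begin{equation}\label{eq:diff}
\Big|\int\big(F'(Y)-F'(\Gamma)\big)[\varphi]\,Z\,d\nu\Big|\le Ce_0 .
\end{equation}

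\emph{Step 3: Poincar\'e inequalities.} Put $G=G_{|\xi|}$ and
\[
\Bb=\int\eta(t)\,G_b(|dz|)\,Z\,d\nu<\infty .
\]
By symmetry, $\eta(t)$ may be replaced here by $\eta(t')$. We claim that
\begin{equation}\label{eq:P}
\int\eta\,\zeta_R\,G(|z-\bar z|)\,dt\,d\vartheta+\sum_{-R\le i<R}\eta(i)\,G(|z_{i+1}-z_i|)\le C_*\Bb+Ce_0 .
\end{equation}
If $s<1$, compare $z(x)$ with its mean over a set $A_i$ for which $\frac12\le|t-i|\le2$, and compare the means over consecutive sets. On the pairs involved, $|\tau|$ and $\Kk$ are comparable to $1$, and $Z=\zeta_R(x)$. So Jensen's inequality gives \eqref{eq:P}.

If $s=1$, we have on the slab $S_i=\{|t-i|\le2\}$
\[
|z(x)-z_i|\le C_*\int_{S_i}|\nabla z|\operatorname{dist}(x,\cdot)^{1-n}=:I_1(x)+I_2(x),
\]
where $I_1$ is the part over $\{\zeta_R=1\}$. Where $\zeta_R>0$, the left side is at most $C$ by \eqref{eq:growth}. There $G(|z-z_i|)\le C_*G(I_1)+CI_2$. The first term is handled by Jensen's inequality. For the second,
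\[
\int_{S_i}I_2\le C\int_{S_i\cap\{\zeta_R<1\}}|\nabla z| .
\]
Each ball $6B_l$ meeting $S_i$ contributes at most $C(r_l/|x_l|)^{n-1}\le C\lambda_l$. The cutoff $\chi$ contributes at most $C$, and only if $|i|\ge R-2$. Summing with the weights $\eta(i)$, and averaging over $A_{i+1}$ for the differences $z_{i+1}-z_i$, proves \eqref{eq:P}.

Now define
\[
\varphi=\eta z-\int_{-R}^t\dot\eta\,\bar z .
\]
By \eqref{eq:moments}, the integral can be taken over the half-line from $t$ away from $0$. Hence $|\varphi|\le C(1+|t|)\eta\le Ce^{-c|t|}$ on $\{\zeta_R>0\}$. Since $z_0=0$ and $\eta$ decreases in $|t|$, telescoping, Jensen's inequality and \eqref{eq:P} also give
\begin{equation}\label{eq:P2}
\int\eta\,\zeta_R\big(G(|z|)+G(|\varphi|/\eta)\big)\,dt\,d\vartheta\le R_*^C(\Bb+e_0).
\end{equation}

\emph{Step 4: the energy estimate.} We show that
\begin{equation}\label{eq:energy}
\Bb\le Ce_0 .
\end{equation}
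For $s<1$ we have $d\varphi=\eta(t')dz+\int_{t'}^t\dot\eta\,(z(x)-\bar z)$. For $s=1$ we have $d\varphi=\eta\,dz+\dot\eta(z-\bar z)\tau$. In both cases
\[
|d\varphi-\eta(t')dz|\le\kappa\,\eta(t)|\tau|\,\varpi,
\]
where
\[
\varpi=e^{\kappa|\tau|}\Big(|z(x)-\bar z(t)|+\sum_{|i-t|\le|\tau|+3}|z_{i+1}-z_i|\Big).
\]
By \eqref{eq:mom} and \eqref{eq:P}, for small $\kappa$,
\begin{equation}\label{eq:varpi}
\int\eta(t)\,G_b(|\tau|\varpi)\,Z\,d\nu=\int\eta(t)|\tau|^pG(\varpi)\,Z\,d\nu\le C_*\Bb+Ce_0 .
\end{equation}
Therefore
\[
\int(J(dY)-J(d\Gamma))\cdot d\varphi\,Z\,d\nu\ge(C_*^{-1}-C_*\kappa)\Bb-Ce_0 .
\]
Fix $\kappa$ so that the coefficient of $\Bb$ is positive.

It remains to estimate the terms coming from $F_1$. Put $v=|dz|+|\tau||z(x)|$. Since $|\xi|+|z|\le CR_*$, we have $b^{p-1}|z|\le CR_*G_b^\circ(|\tau||z|)$. Changing first $X$ and then $W$, we obtain from \eqref{eq:F1}
\begin{align*}
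|\partial_WF_1(Y)-\partial_WF_1(\Gamma)|&\le\eps R_*^C\,G_b^\circ(v),\\
|\partial_XF_1(Y)-\partial_XF_1(\Gamma)|&\le\eps R_*^C\big(G_b(|dz|)+|\tau|G_b^\circ(v)\big).
\end{align*}
Multiply these by $|d\varphi|$ and by $|\varphi(x)|\le CR_*\eta(t)$, respectively. Use $G_b^\circ(v)v'\le G_b(v)+G_b(v')$, followed by \eqref{eq:mom}, \eqref{eq:P2} and \eqref{eq:varpi}. The total is at most $\eps R_*^C(\Bb+e_0)$. Now \eqref{eq:diff} yields \eqref{eq:energy} for small $\eps$.

\emph{Step 5: the change of $H$.} Let $\phi=\psi_1-\psi_0$, which is supported in $\{|t|\le2\}$. All integrands in this step vanish unless $|t|\le2$ or $|t'|\le2$. By \eqref{eq:growth},
\[
H_1-H_0=\int\Hh_\phi(Y)\,Z\,d\nu+O(e^{-cR}).
\]
If $\xi=0$, the integral is $O(\Bb)$ and we are done. Let $\xi\ne0$.

For smooth $\tilde Y$, integration by parts along $\phi(t)\partial_t+\phi(t')\partial_{t'}$ (along $\phi\,\partial_t$ if $s=1$) gives the Pohozaev identity
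\begin{equation}\label{eq:poho}
\int F'(\tilde Y)[\phi\,\partial_t\tilde Y]\,d\nu=-\int\Hh_\phi(\tilde Y)\,d\nu .
\end{equation}
Here we integrate over $|t|,|t'|<2R_*$. For $s<1$ the diagonal gives no boundary term, because $p>n$. Taking $\tilde Y=\Gamma$, and using \eqref{eq:res} and \eqref{eq:source}, we get
\begin{equation}\label{eq:order0}
\int\Hh_\phi(\Gamma)\,Z\,d\nu=O(e_0).
\end{equation}

Next differentiate \eqref{eq:poho} at $\Gamma$ in a smooth direction $w$ supported in $\{|t|\le R_*\}$. By \eqref{eq:res},
\[
\int\Big(\Hh_\phi'(\Gamma)[w]+F''(\Gamma)[\phi\dot\Gamma,w]\Big)d\nu=\int\partial_t(\phi f)\cdot w\,dt\,d\vartheta .
\]
Since $|d(\phi\dot\Gamma)|\le Cb$, the coefficient of $dw$ on the left is $O(|\tau|^{p-1})$, and that of $w(x)$ is $O(\eps R_*|\tau|^p)$. So the identity extends by approximation to $w=\zeta_Rz$. By \eqref{eq:prod} and \eqref{eq:source},
\begin{equation}\label{eq:order1}
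\int\Big(\Hh_\phi'(\Gamma)[z]+F''(\Gamma)[\phi\dot\Gamma,z]\Big)Z\,d\nu=O(e_0).
\end{equation}

Finally, let $P$ be either $\Hh_\phi(\cdot)$ or $F'(\cdot)[\phi\dot\Gamma]$. Then
\[
|P(Y)-P(\Gamma)-P'(\Gamma)[z]|\le CG_b(|dz|)+\eps R_*^C|\tau|^pG(|z(x)|).
\]
If $|dz|\le|d\Gamma|/2$, this follows from Taylor's formula, \eqref{eq:F1}, and $|\xi|^p|z|^2\le CR_*^2G(|z|)$. Otherwise each term on the left is $O(|dz|^p)$. By \eqref{eq:P2} and \eqref{eq:energy}, both remainders have integral $O(e_0)$ with respect to $Z\,d\nu$. Combining this with \eqref{eq:order0}, \eqref{eq:order1} and \eqref{eq:diff}, we conclude that
\begin{align*}
\int\Hh_\phi(Y)\,Z\,d\nu&=-\int F''(\Gamma)[\phi\dot\Gamma,z]\,Z\,d\nu+O(e_0)\\
&=-\int\big(F'(Y)-F'(\Gamma)\big)[\phi\dot\Gamma]\,Z\,d\nu+O(e_0)=O(e_0).
\end{align*}
This is the first assertion of Lemma~\ref{la:ham}.

\emph{Step 6: the value of $H$.} Let $e_0\to0$, so that $\eps\to0$ and $R\to\infty$. Fix $L_0>2$. The pairs with $\max\{|t|,|t'|\}>L_0$ contribute to $H_0$ and $T_0$ only if $|\tau|\ge L_0-2$. By \eqref{eq:growth} and \eqref{eq:hold}, their contribution is $O(e^{-cL_0})$. The same holds for the function $\xi t$ in place of $U$.

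On the other pairs we use $v^p\le\lambda|\tau|^p+C_\lambda G_b(v)$, valid for every $\lambda>0$. With \eqref{eq:energy}, it gives $\int|dz|^pZ\,d\nu\to0$, and hence $\int|dU-\xi\tau|^pZ\,d\nu\to0$. By \eqref{eq:source}, we may insert the factor $Z$ into $T_0$, and remove it from the integrals of $\xi\tau$, at a cost $C_{L_0}e_0$. Thus $H_0$ and $T_0$ differ by $o(1)$ from their values for the function $\xi t$ on the whole cylinder.

Put $c_0=|\mathbb S^{n-1}|\int|\tau|^p\Kk_0\,d\tau$ if $s<1$, and $c_0=|\mathbb S^{n-1}|$ if $s=1$. We have $\int\dot\psi_0\,dt=-1$. For $s<1$ we also use
\[
\int(\psi_0(t)-\psi_0(t-\tau))\,dt=-\tau,\qquad\int\tau|\tau|^p\,\partial_\tau\Kk_0\,d\tau=-(p+1)\int|\tau|^p\Kk_0\,d\tau .
\]
In both cases we obtain
\[
T_0=-c_0J(\xi)+o(1),\qquad H_0=\frac{p-1}{p}\,c_0|\xi|^p+o(1).
\]
This is the second assertion, with $c_1=\frac{p-1}pc_0^{1-p'}$. \qed

\appendix
\section{Comparison curves}
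We keep the notation $F,\Psi,R_*$ of Section~\ref{s:neck}. For $s<1$, geodesics do not in general solve the nonlocal equation, so we correct them to high order.

\begin{lemma}\label{la:curve}
Fix $C_0$ and let $\eps$ be small. For $|X_0|,|\xi|\le C_0$ there is a smooth curve $\Gamma:[-2R_*,2R_*]\to T_Q\Nn$, depending continuously on $(X_0,\xi)$, with $\|\Gamma-X_0-\xi t\|_{C^2}\le\eps R_*^C|\xi|$. There is also a function $f(t)$ with $\|f\|_{C^1([-R_*,R_*])}\le\eps^{p+1}$ such that
\begin{equation}\label{eq:res}
\int_{\{|t|,|t'|<2R_*\}}F'(\Gamma)[w]\,d\nu=\int f\cdot w\,dt\,d\vartheta
\end{equation}
for all test functions $w$ supported in $\{|t|\le R_*\}$. Here $\nu$ is taken on the whole cylinder.
\end{lemma}
\begin{proof}
If $s=1$, let $\Gamma$ be the geodesic of the metric $D\Psi(\eps X)^TD\Psi(\eps X)$ with initial data $(X_0,\xi)$. The Christoffel symbols are $O(\eps)$, and $f=0$. If $\xi=0$, let $\Gamma=X_0$.

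Now let $s<1$ and $\xi\ne0$. Write $\xi=|\xi|e$ and $\lambda=\eps|\xi|$, and fix an integer $i_0\ge p+1$. We look for
\[
\Gamma=X_0+|\xi|P,\qquad P(t)=te+\sum_{i=1}^{i_0}\lambda^iP_i(t),
\]
with polynomials $P_i$ satisfying $P_i(0)=\dot P_i(0)=0$. We regard $\eps X_0$ and $e$ as parameters. Put
\[
W=\int_0^1\big(D\Psi(\eps X_0+\lambda P)\dot P\big)(t-\varsigma\tau)\,d\varsigma,\qquad S=D\Psi(\eps X_0+\lambda P(t))^TJ(W).
\]
Then $\Psi(\eps\Gamma(t))-\Psi(\eps\Gamma(t'))=\eps|\xi|\tau W$. Symmetrizing over $\{|\tau|>\varrho\}$ and letting $\varrho\to0$ gives \eqref{eq:res} with
\[
f(t)=2|\xi|^{p-1}\,\mathrm{p.v.}\!\int_{|t-\tau|<2R_*}S(\lambda,t,\tau)\,|\tau|^{p-2}\tau\,\Kk_0(\tau)\,d\tau .
\]

At $\lambda=0$ the vector $W$ is a nonzero constant. So $S$ is smooth for the values in question, and its Taylor coefficients $S_i$ in $\lambda$ are polynomials in $(t,\tau)$. The coefficient $S_0$ is constant. For $i\ge1$,
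\[
S_i=A\int_0^1\dot P_i(t-\varsigma\tau)\,d\varsigma+\tilde S_i ,
\]
where $A$ is a positive definite matrix and $\tilde S_i$ depends only on $P_1,\dots,P_{i-1}$.

Integrate against $|\tau|^{p-2}\tau\Kk_0$ over $\R$, in the principal value sense. Then $S_0$ gives $0$, and $\tilde S_i$ gives a polynomial in $t$. The first part of $S_i$ gives
\[
-A\sum_{l\ge1}\frac{P_i^{(2l)}(t)}{(2l)!}\int|\tau|^{p-2+2l}\Kk_0\,d\tau .
\]
The coefficient for $l=1$ is nonzero. So this operator maps the polynomials with $P_i(0)=\dot P_i(0)=0$ bijectively onto all polynomials. We can therefore choose $P_1,\dots,P_{i_0}$ successively so that all these integrals vanish. Their degrees and coefficients are uniformly bounded, and they depend continuously on the parameters.

The Taylor remainder of $S$ and its derivatives up to order two in $(t,\tau)$ are $O(\lambda^{i_0+1}R_*^C)$. As $\Kk_0$ is even and satisfies \eqref{eq:mom}, the remainder contributes $O(\lambda^{i_0+1}R_*^C)$ to $\|f\|_{C^1}$. Restricting the integral to $|t-\tau|<2R_*$ contributes $O(e^{-R_*/2})$. The sum is less than $\eps^{p+1}$ for small $\eps$.
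\end{proof}

\end{document}
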